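\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bK}{\mathbf{K}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Ex}{\mathbb{E}}

\title[Hilbert's basis theorem up to integral closure]{Hilbert's basis theorem up to integral closure \\ for twisted commutative algebras}
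\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every ideal of a finitely generated twisted commutative algebra over the complex numbers is integral over a finitely generated ideal. This extends Draisma's noetherianity theorem from radical ideals to integrally closed ideals, with no restriction on degrees. We also prove a {\L}ojasiewicz inequality for $\GL$-invariant equations on tensors in which neither the exponent nor the constant depends on the dimension. Both results come from a uniformization theorem that moves the question to a single finite dimensional affine space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The noetherianity problem}

For partitions $\lambda,\mu,\nu$ of the same size, let $\bK_{\lambda,\mu,\nu}$ be the multiplicity space whose dimension is the Kronecker coefficient. These spaces fit together into a ring: writing $\bS_\lambda$ for the Schur functor,
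\begin{equation} \label{eq:kron}
\bC[V_1 \otimes V_2 \otimes V_3] = \bigoplus_{\lambda,\mu,\nu} \bK_{\lambda,\mu,\nu} \otimes \bS_\lambda(V_1^*) \otimes \bS_\mu(V_2^*) \otimes \bS_\nu(V_3^*).
\end{equation}
Sam and Snowden \cite{SS} proved Stembridge's stability conjecture by recognizing sequences of these spaces as finitely generated modules over noetherian rings. Their argument fixes the dimensions of the $V_i$, that is, the number of rows. Finiteness statements that are uniform in the number of rows call for a Hilbert basis theorem that holds in all dimensions at once. The setting for this, to which the last section of \cite{SS} points, is the theory of twisted commutative algebras (tca's).

A {\bf polynomial functor} $P$ is a finite direct sum of Schur functors, applied to finite dimensional complex vector spaces. Constant summands are allowed. For a linear map $g \colon V \to U$ and $T \in P(V)$ we write $gT$ for $P(g)(T)$. Let $A_P$ denote the system of polynomial rings $\bC[P(V)]$. Every finitely generated tca over $\bC$ is a quotient of some $A_P$; see \cite{expos}.

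\begin{definition}
An {\bf ideal} $I$ of $A_P$ is a system of ideals $I(V) \subset \bC[P(V)]$ such that $T \mapsto f(gT)$ belongs to $I(V)$ whenever $f \in I(U)$ and $g \in \Hom(V,U)$. It is {\bf finitely generated} if it is the smallest ideal containing some finite set of polynomials.
\end{definition}

The central problem of the subject is the following (see the introduction of \cite{CDS}).

\begin{problem} \label{mainprob}
Is every ideal of $A_P$ finitely generated?
\end{problem}

For arbitrary $P$, the main known result is Draisma's theorem \cite{draisma}: every ideal has the same \emph{radical} as a finitely generated one. Thus finitely many equations determine where an ideal vanishes. We prove that every ideal has the same \emph{integral closure} as a finitely generated one. Thus finitely many equations determine how fast an ideal vanishes along every curve, in every dimension. We do not settle Problem~\ref{mainprob} itself.

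\subsection{Statement of results}

A {\bf morphism} $e \colon P \to E$ of polynomial functors is a system of polynomial maps $P(V) \to E(V)$, of bounded degree, that commute with all linear maps $V \to U$. We say that $e$ {\bf lies in} the ideal $I$ if all its coordinates do. A morphism thus packages a finitely generated system of equations.

We give all vector spaces Hermitian inner products. An embedding of $P$ into a direct sum of tensor powers then gives $P(V)$ the usual Euclidean (Frobenius) norm.

Call a polynomial functor $Q$ {\bf pure} if $Q(0)=0$. In this case the morphisms $Q \to P$ form a \emph{finite dimensional} vector space $\Map(Q,P)$, on which we fix a norm. An ideal $I$ of $A_P$ determines an ordinary ideal
\[
I^Q \subset \bC[\Map(Q,P)],
\]
generated by the functions $\varphi \mapsto f(\varphi(q))$ with $f \in I(U)$ and $q \in Q(U)$, for all $U$. The zeros of $I^Q$ are the morphisms whose image is contained in the zero locus of $I$. Our main theorem is as follows.

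\begin{theorem} \label{mainthm}
Let $I$ be any ideal of $A_P$. There are a pure polynomial functor $Q$ and a morphism $e$ lying in $I$ with the following property. Given $M>0$, one can choose, for every $V$ and every $T \in P(V)$ with $\|T\| \le M$, elements $\varphi_T \in \Map(Q,P)$ and $q_T \in Q(V)$ such that
\begin{enumerate}[\rm (a)]
\item $T=\varphi_T(q_T)$;
\item $\|\varphi_T\| \le C$ and $\|q_T\| \le C$;
\item $|c(\varphi_T)| \le C_c \, \|e(T)\|$ for every $c \in I^Q$.
\end{enumerate}
The constants $C$ and $C_c$ do not depend on $V$ or $T$.
\end{theorem}

In words, a tensor that nearly satisfies $e$ is the value of a formula of bounded size that nearly satisfies all of $I$ \emph{identically}.

Recall that an element $f$ of a ring is {\bf integral} over an ideal $\mathfrak{a}$ if $f^m+a_1f^{m-1}+\cdots+a_m=0$ for some $m \ge 1$ and $a_i \in \mathfrak{a}^i$. These elements form the integral closure $\overline{\mathfrak{a}}$, which lies between $\mathfrak{a}$ and its radical. We apply this notion to an ideal of $A_P$ one $V$ at a time.

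\begin{corollary} \label{cor:basis}
Every ideal $I$ of $A_P$ contains a finitely generated ideal $J$ such that $I(V) \subset \overline{J(V)}$ for all $V$. In particular, the integrally closed ideals of $A_P$ satisfy the ascending chain condition.
\end{corollary}

\begin{proof}
Let $J$ be generated by the coordinates of the morphism $e$ of Theorem~\ref{mainthm}. Fix $V$ and $f \in I(V)$. Then $f(\varphi(q))$ is a polynomial in $q \in Q(V)$ whose coefficients lie in $I^Q$. By the theorem, $|f(T)|=|f(\varphi_T(q_T))|$ is at most a constant times $\|e(T)\|$ on each bounded subset of $P(V)$. So $f \in \overline{J(V)}$ by Theorem~\ref{thm:classical}(a).

If $I$ is the union of an ascending chain of integrally closed ideals, then $J$ is contained in some member of the chain, and hence so is $I$.
\end{proof}

The corollary passes to quotients, so it holds for all finitely generated tca's over $\bC$. The next corollary is of interest even though it concerns finitely generated ideals.

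\begin{corollary} \label{cor:loj}
Let $\epsilon \colon P \to E$ be a morphism whose zero loci $X(V) \subset P(V)$ are nonempty. There are constants $k$ and $C$ such that
\[
\dist(T,X(V))^k \le C\, \|\epsilon(T)\|
\]
for every $V$ and every $T \in P(V)$ with $\|T\| \le 1$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{mainthm} to the ideal $I$ generated by the coordinates of $\epsilon$. By Lemma~\ref{lem:dom}, we may replace $e$ by $\epsilon$ in (c). Let $c_1,\dots,c_m$ generate $I^Q$, and let $Z$ be their zero locus. It is nonempty, since it contains $\varphi_T$ whenever $T \in X(V)$.

The classical {\L}ojasiewicz inequality (Theorem~\ref{thm:classical}(b)), applied to the $c_i$ on a ball in $\Map(Q,P)$, gives $\varphi \in Z$ with $\|\varphi-\varphi_T\|^k \le C' \|\epsilon(T)\|$. The tensor $\varphi(q_T)$ lies in $X(V)$. Since $q_T$ is bounded, its distance from $T=\varphi_T(q_T)$ is at most a constant times $\|\varphi-\varphi_T\|$, by Lemma~\ref{lem:norm}.
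\end{proof}

\begin{example}
Consider an ideal of the ring \eqref{eq:kron} that is functorial in $V_1$, $V_2$, $V_3$. It is given by subspaces $I_{\lambda,\mu,\nu} \subset \bK_{\lambda,\mu,\nu}$. Embed the $V_i$ in a common space $V$ and take $P(V)=V^{\otimes 3}$. Corollary~\ref{cor:basis} then shows that the whole ideal, with no bound on the number of rows, is integral over the ideal generated by finitely many of the $I_{\lambda,\mu,\nu}$. Corollary~\ref{cor:loj} shows that these finitely many subspaces control the distance to the zero locus, uniformly in the dimensions.
\end{example}

\subsection{Related work}

Problem~\ref{mainprob} has a positive answer for some $P$ of small degree, for instance for sums of copies of $V$ \cite{snowden} and for $\Sym^2$ and $\bigwedge^2$ \cite{NSS}. Ganapathy \cite{ganapathy} showed that the answer is negative in characteristic two.

The closest earlier work is \cite{draisma}. We do not use its main theorem, which over $\bC$ follows from Corollary~\ref{cor:basis}, but we use two of its ideas. These are the induction on the top degree part of $P$, and the elimination of a top degree summand by shifting and dividing by a derivative. Draisma treats the locus where that derivative vanishes separately, and this loses the information about rates of vanishing. Here we work arbitrarily close to that locus, and use the inductive hypothesis to cancel the small denominator.

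Bik, Draisma, Eggermont and Snowden \cite{BDES1, BDES2} introduced the mapping spaces $\Map(Q,P)$ and used them to parametrize $\GL$-varieties and to study limits of tensors. Theorem~\ref{mainthm} is in the spirit of their unirationality theorem. What it adds are the bounds (b) and the estimate (c) for tensors off the variety.

Random restriction combined with Gaussian anticoncentration is a familiar source of dimension-free estimates; see Kane's structure theorem \cite{kane}. Induction through derivative ideals is familiar from resolution of singularities.

\subsection{Outline of paper}

Section~\ref{sec:bg} collects the elementary estimates we need, and \S\ref{sec:proof} proves Theorem~\ref{mainthm}. In \S\ref{sec:rmk} we give further consequences. They include a uniform Nullstellensatz, decompositions of forms with bounded factors, and a characterization of the properties of entangled states that can be tested independently of dimension.

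\section{Background} \label{sec:bg}

\subsection{Norms and morphisms}

The facts about polynomial functors used here can be found in \cite{expos}. Polynomial functors and natural linear maps form a semisimple category. We write $P_d$ for the sum of the summands $\bS_\lambda$ of $P$ with $|\lambda|=d$, and $\deg P$ for the largest $d$ with $P_d \ne 0$ (or $0$ if $P=0$). By polarization, a morphism $e \colon P \to E$ is a finite sum
\begin{equation} \label{eq:polar}
e(T)=\sum_k e_k(T^{\otimes k})
\end{equation}
with $e_k \colon P^{\otimes k} \to E$ natural and linear. If $P$ is pure then $e_k=0$ for $k>\deg E$, so $\Map(P,E)$ is indeed finite dimensional.

From now on, $a \lesssim b$ means $a \le Cb$, where $C$ is independent of $V$ and of the tensors over $V$ under consideration. The constant may depend on the functors, morphisms and polynomials involved, on fixed auxiliary spaces $U$ and fixed tensors over them, and on the bound $M$. A quantity is {\bf bounded} if its norm is $\lesssim 1$.

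\begin{lemma} \label{lem:norm}
A natural linear map $\ell \colon P \to E$ satisfies $\|\ell(T)\| \lesssim \|T\|$. Consequently, morphisms take bounded tensors to bounded tensors. If $Q$ is pure and $q \in Q(V)$ is bounded, then $\|\varphi(q)\| \lesssim \|\varphi\|$ uniformly in $\varphi \in \Map(Q,P)$.
\end{lemma}

\begin{proof}
By semisimplicity, $\ell$ extends to the ambient sums of tensor powers. By Schur--Weyl duality, a natural linear map $V^{\otimes a} \to V^{\otimes b}$ vanishes unless $a=b$. In that case it is a fixed linear combination of permutations, which are isometries. The other statements follow from \eqref{eq:polar} and a choice of basis of $\Map(Q,P)$.
\end{proof}

In particular, different embeddings of $P$ give uniformly equivalent norms. For fixed $U$, the functor $V \mapsto P(U \oplus V)$ is again polynomial, and its norm is of the same kind. An isometric inclusion $V \subset V'$ induces an isometric inclusion $P(V) \subset P(V')$, which we use without comment. Direct sums are always orthogonal.

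\subsection{Ideals}

Let $f \in \bC[P(U)]$. For $T \in P(V)$, let $e_f(T)$ be the polynomial function
\[
e_f(T) \colon \Hom(V,U) \to \bC, \qquad g \mapsto f(gT).
\]
Its degree is at most $D=\deg f \cdot \deg P$. So $e_f$ is a morphism from $P$ to the polynomial functor $E_f(V)=\bigoplus_{k \le D} \Sym^k(U^* \otimes V)$. The coordinates of $e_f$ span the same space as the functions $T \mapsto f(gT)$. Hence they generate the same ideal of $A_P$ as $f$ does.

Conversely, the coordinates of any morphism $e \colon P \to E$ generate a finitely generated ideal. Indeed, each simple summand of $V \mapsto E(V)^*$ is generated by any one nonzero element.

\begin{lemma} \label{lem:dom}
Let $I$ be the ideal generated by the coordinates of a family of morphisms $e_i \colon P \to E_i$, and let $e \colon P \to E$ lie in $I$. Then there is a finite set $S$ of indices such that $\|e(T)\| \lesssim \sum_{i \in S} \|e_i(T)\|$ for bounded $T$.
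\end{lemma}

\begin{proof}
We have a natural surjection $\bigoplus_i \bC[P(V)] \otimes E_i(V)^* \to I(V)$, and $e$ gives a natural map $E(V)^* \to I(V)$. All these functors are direct sums of Schur functors of $V^*$, so the second map lifts through the first. Since $E$ has finite length, the lift involves only finitely many $i$ and finitely many degrees. Dualizing, we get a finite sum
\[
e(T)=\sum_{i,k} \beta_{i,k}(T^{\otimes k} \otimes e_i(T))
\]
with $\beta_{i,k}$ natural and linear. Now apply Lemma~\ref{lem:norm}.
\end{proof}

Say that a morphism $e$ lying in $I$ {\bf controls} $I$ if, for every morphism $e'$ lying in $I$, we have $\|e'(T)\| \lesssim \|e(T)\|$ for bounded $T$.

\begin{lemma} \label{lem:control}
Suppose that Theorem~\ref{mainthm} holds for $I$, with data $Q$ and $e$. If $e' \colon P \to E'$ lies in $I$, then $\|e' \circ \varphi_T\| \lesssim \|e(T)\|$, where the norm on the left is that of $\Map(Q,E')$. In particular, $e$ controls $I$.
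\end{lemma}

\begin{proof}
The functionals $\psi \mapsto \xi(\psi(q))$, with $q \in Q(U)$ and $\xi \in E'(U)^*$, span the dual of $\Map(Q,E')$. Hence the coordinates of $e' \circ \varphi$, as functions of $\varphi$, lie in $I^Q$, and the first statement follows from (c). The second follows from $e'(T)=(e' \circ \varphi_T)(q_T)$ and Lemma~\ref{lem:norm}.
\end{proof}

\subsection{Random restrictions}

Fix $U$, and let $g \in \Hom(V,U)$ have independent standard complex Gaussian entries in orthonormal bases. If $u$ is a polynomial in $g$ with homogeneous parts $u_k \in \Sym^k(U^* \otimes V)$, viewed as symmetric tensors, then $\Ex |u(g)|^2=\sum_k k!\, \|u_k\|^2$. So we may take the Gaussian $L^2$ norm as the norm on $E_f(V)$, and we do.

\begin{lemma} \label{lem:random}
Let $h \in \bC[P(U)]$ and let $e \colon P \to E$ be a morphism. For every $T \in P(V)$ there is $g \in \Hom(V,U)$ such that, with $G=(g,1) \colon V \to U \oplus V$,
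\[
|h(gT)| \ge \tfrac12 \|e_h(T)\|, \qquad \|GT\| \lesssim \|T\|, \qquad \|e(GT)\| \lesssim \|e(T)\|.
\]
\end{lemma}

\begin{proof}
Let $g$ be Gaussian and put $u=e_h(T)$. Multiplication of polynomials of bounded degree is a natural linear map, so $\Ex |u(g)|^4=\|u^2\|^2 \lesssim \|u\|^4$. By the Paley--Zygmund inequality, the first condition holds with probability at least some $p>0$ independent of $V$ and $T$.

By Wick's formula,
\[
\Ex\, (g^*g)^{\otimes j}=\sum_{\sigma \in S_j} (\dim U)^{\cyc(\sigma)} \sigma,
\]
where $\cyc(\sigma)$ is the number of cycles. The operator norm of this sum is bounded independently of $V$. Since $G^*G=1+g^*g$, the same is true of $\Ex\, (G^*G)^{\otimes k}$ for each $k$. Therefore $\Ex \|GT\|^2 \lesssim \|T\|^2$. Since $e(GT)=G\,e(T)$, also $\Ex \|e(GT)\|^2 \lesssim \|e(T)\|^2$. By Markov's inequality, for suitable constants each of the last two conditions fails with probability at most $p/3$.
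\end{proof}

\subsection{Two classical inequalities}

\begin{theorem} \label{thm:classical}
Let $\mathfrak{a}=(a_1,\dots,a_m)$ be an ideal of $\bC[x_1,\dots,x_n]$ with zero locus $Z$.
\begin{enumerate}[\rm (a)]
\item A polynomial $f$ lies in $\overline{\mathfrak{a}}$ if and only if, on each bounded subset of $\bC^n$, we have $|f| \le C \max_i |a_i|$ for some $C$.
\item If $Z \ne \emptyset$, then on each bounded subset of $\bC^n$ we have $\dist(x,Z)^k \le C \max_i |a_i(x)|$ for some $k$ and $C$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), see \cite[Th\'eor\`eme 2.1]{LT} or \cite[\S 9.6.A]{laz}. For (b), see \cite[Corollary 2.6.7]{BCR}.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}} \label{sec:proof}

We prove the theorem together with the following addendum:
\begin{equation} \label{eq:add}
\text{$\deg Q \le \deg P$, and if $d=\deg P$ is positive then $Q_d \cong P_d$.}
\end{equation}
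We use induction on $d=\deg P$ and, for fixed $d$, on the number of simple summands of $P_d$.

If $d=0$ then $P(V)=\bC^n$ for all $V$, and $I$ is an ordinary ideal. By the Hilbert basis theorem we may take for $e$ a finite list of generators. With $Q=0$ and $\varphi_T=T$, the theorem holds.

Assume $d>0$ and write $P=P^\circ \oplus W$, where $W$ is simple of degree $d$. We write $T=(y,w)$ accordingly. Call a polynomial functor {\bf small} if its degree is at most $d$ and its degree $d$ part is isomorphic to $P^\circ_d$. By induction, the theorem holds for every ideal over a small functor, and the resulting $Q$ is again small. Any finite collection of small pure functors embeds in a single small pure functor: keep the common degree $d$ part and add up the rest.

For $x \in W(V)$, let $\partial_x$ be the derivative in the direction $x$ on $P(V)$. For an ideal $J$ of $A_P$, let $\partial J$ be the ideal generated by $J$ and all $\partial_x f$ with $f \in J(V)$ and $x \in W(V)$.

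The plan is to write $T=\alpha(q)+tr$, where $q$ belongs to a small functor, $r \in W(V)$, and $t$ is a scalar. We will choose $t$ so small that changing $r$ has no essential effect on the size of $I$. The first lemma is a quantitative form of Draisma's elimination step \cite{draisma}.

\begin{lemma} \label{lem:elim}
Let $f \in \bC[P(U)]$ and $x \in W(U)$, and put $h=\partial_x f$. There are a small functor $P'$ and morphisms $\eta \colon P' \to P^\circ$ and $\psi \colon P' \to W$ with the following property. For every bounded $T=(y,w) \in P(V)$, there are a bounded $S' \in P'(V)$ and $b \in \bC$ such that
\[
\eta(S')=y, \qquad |b| \ge \tfrac12 \|e_h(T)\|, \qquad \|bw-\psi(S')\| \lesssim \|e_f(T)\|.
\]
\end{lemma}

\begin{proof}
Decompose $S \in P(U \oplus V)$ as $S_0+\cdots+S_d$ according to degree in $V$. Then $S_0 \in P(U)$ and $S_d \in P_d(V)=P^\circ_d(V) \oplus W(V)$. Thus $P(U \oplus V)=P'(V) \oplus W(V)$ with $P'$ small, and we write $S=(S',w_S)$. The projection $U \oplus V \to V$ sends $S$ to $(\eta(S'),w_S)$ for a natural linear map $\eta$.

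For $u \in \Hom(V,U)$, let $\gamma_u \colon U \oplus V \to U$ be the identity on $U$ and $u$ on $V$. Then $\gamma_u S_k$ is homogeneous of degree $k$ in $u$, with $\gamma_u S_0=S_0$ and $\gamma_u S_d=uS_d$. By Taylor's formula, the part of $f(\gamma_u S)$ of degree $d$ in $u$ is
\begin{equation} \label{eq:taylor}
(\partial_{uw_S} f)(S_0) + (\text{a polynomial in $u$ and $S'$}).
\end{equation}
Consider the map $W(U)^* \otimes W(V) \to \Sym^d(U^* \otimes V)$ that sends $\xi \otimes w$ to the polynomial $u \mapsto \xi(uw)$. It is the inclusion of a summand in the Cauchy decomposition, so it has a retraction that is natural in $V$. Follow this retraction by contraction with $x$, and apply the result to \eqref{eq:taylor}. We obtain
\[
\rho(S)=h(S_0)\,w_S-\psi(S') \in W(V)
\]
for some morphism $\psi \colon P' \to W$. By construction, $\rho(S)$ is the image of $e_f(S)$ under a linear map $E_f(U \oplus V) \to W(V)$ that is natural in $V$. Hence $\|\rho(S)\| \lesssim \|e_f(S)\|$.

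Given $T$, choose $g$ by Lemma~\ref{lem:random} with $e=e_f$, and put $S=GT$. Then $S$ is bounded, $S_0=gT$, and $(\eta(S'),w_S)=T$. The lemma holds with $b=h(gT)$.
\end{proof}

The scalar $b$ can be arbitrarily small. The next lemma uses the inductive hypothesis to cancel it from the fraction $\psi(S')/b$.

\begin{lemma} \label{lem:approx}
Let $J$ be an ideal of $A_P$ and let $e'$ be a morphism lying in $\partial J$. There are a morphism $e$ lying in $J$ and a small pure functor $Q'$ with the following property. Let $T \in P(V)$ be bounded and let $t \in [0,1]$. Suppose that either $t=1$, or else $e'(T) \ne 0$ and $\|e(T)\| \le t\, \|e'(T)\|$. Then
\begin{equation} \label{eq:decomp}
T=\alpha(q)+tr
\end{equation}
with $\alpha \in \Map(Q',P)$, $q \in Q'(V)$ and $r \in W(V)$ all bounded, uniformly in $t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dom}, there are finitely many $f_i \in J(U_i)$ and derivatives $h_i=\partial_{x_i} f_i$ such that, with $e=(e_{f_i})_i$,
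\begin{equation} \label{eq:max}
\|e'(T)\| \lesssim \max \big( \|e(T)\|,\ \max\nolimits_i \|e_{h_i}(T)\| \big).
\end{equation}
We distinguish finitely many cases. It suffices to find a suitable $Q'$ in each case, since we can then embed these functors in a common one.

Suppose first that $t=1$, or that the maximum in \eqref{eq:max} is $\|e(T)\|$. In both situations $1 \lesssim t$. Write $y=y_0+q$, where $y_0$ is the component of degree $0$ and $q$ belongs to the pure part $Q'$ of $P^\circ$. Let $\alpha$ be the morphism that adds $y_0$, and put $r=w/t$. This gives \eqref{eq:decomp}.

Otherwise $t<1$ and the maximum is $\|e_{h_i}(T)\|$ for some $i$. Apply Lemma~\ref{lem:elim} to $f_i$ and $x_i$. We get $0<\|e'(T)\| \lesssim |b|$, and therefore
\[
\|bw-\psi(S')\| \lesssim \|e(T)\| \le t\, \|e'(T)\| \lesssim t\,|b|.
\]
So $w=\psi(S')/b+tr$ with $r$ bounded; if $t=0$ we take $r=0$. Since $w$ is bounded, it follows that $\|\psi(S')\| \lesssim |b|$.

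Now apply Theorem~\ref{mainthm} to the small functor $P'$ and the ideal generated by the coordinates of $\psi$. We obtain a small pure functor $Q'$, independent of $T$, and an expression $S'=\varphi(q)$ with $\varphi \in \Map(Q',P')$ and $q$ bounded. By Lemmas~\ref{lem:control} and~\ref{lem:dom},
\[
\|\psi \circ \varphi\| \lesssim \|\psi(S')\| \lesssim |b|.
\]
Hence $\alpha=(\eta \circ \varphi,\ b^{-1}\, \psi \circ \varphi)$ is a bounded element of $\Map(Q',P)$. It satisfies $\alpha(q)=(y,\psi(S')/b)$, which gives \eqref{eq:decomp}.
\end{proof}

\begin{proposition} \label{prop:step}
Let $I$ be an ideal of $A_P$ and put $I_j=\partial^j I$. Suppose that every $I_j$ with $j \ge 1$ is controlled by some morphism. Suppose also that, for some $s \ge 1$, a single morphism controls all $I_j$ with $j \ge s$. Then Theorem~\ref{mainthm} and \eqref{eq:add} hold for $I$.
\end{proposition}

\begin{proof}
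\emph{Step 1: the choice of $t$.} We choose morphisms $e_s,\dots,e_0$ in turn, with $e_j$ lying in $I_j$. Let $e_s$ control all $I_j$ with $j \ge s$. Given $e_j$, apply Lemma~\ref{lem:approx} with $J=I_{j-1}$ and $e'=e_j$, and let $e_{j-1}$ be the resulting morphism. If $j-1 \ge 1$, we enlarge $e_{j-1}$ by adding a morphism that controls $I_{j-1}$ as a further component. This does not affect the conclusion of the lemma. Let $Q'$ be a small pure functor that serves for all $s$ applications of the lemma.

Let $T \in P(V)$ be bounded. Put $a_j=\|e_j(T)\|$ for $0 \le j \le s$ and $a_j=a_s$ for $j>s$. Define
\[
t=\min \big( \{1\} \cup \{ a_{j-1}/a_j : 1 \le j \le s,\ a_j \ne 0 \} \big).
\]
Then $ta_j \le a_{j-1}$ for all $j \ge 1$, and so
\begin{equation} \label{eq:newton}
t^j a_j \le a_0 \qquad \text{for all } j \ge 1.
\end{equation}
Either $t=1$, or $a_{j-1}=ta_j$ for some $j \le s$ with $a_j \ne 0$. In both cases Lemma~\ref{lem:approx} gives $T=\alpha(q)+tr$ with $\alpha$, $q$ and $r$ bounded.

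\emph{Step 2: passage to a small functor.} Put $P''=\Map(Q',P) \oplus \bC \oplus Q'$, where the first two summands are constant functors. This functor is small. Define a morphism
\[
\theta \colon P'' \oplus W \to P, \qquad \theta((\alpha,t,q),r)=\alpha(q)+tr.
\]
By Step 1, $T=\theta(z,r)$, where $z=(\alpha,t,q) \in P''(V)$ is bounded. Let $I''$ be the ideal of $A_{P''}$ generated by the polynomials
\begin{equation} \label{eq:gens}
F=f(\theta(-,r_0)) \in \bC[P''(U)], \qquad f \in I(U), \quad r_0 \in W(U).
\end{equation}
By induction, the theorem holds for $I''$. This gives a small pure functor $Q''$, a morphism $e''$ lying in $I''$, and an expression $z=\varphi''(q'')$ with $\varphi''$ and $q''$ bounded. Define
\[
Q=Q'' \oplus W, \qquad q_T=(q'',r), \qquad \varphi_T=\theta \circ (\varphi'' \times 1_W).
\]
Then \eqref{eq:add} and (a) hold. So does (b), since $\varphi_T$ is a fixed polynomial function of $\varphi''$.

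Consider a generator $c(\varphi)=f(\varphi(q_0,r_0))$ of $I^Q$, where $f \in I(U)$ and $(q_0,r_0) \in Q(U)$. With $F$ as in \eqref{eq:gens}, we have $c(\varphi_T)=F(\varphi''(q_0))$. This is the value at $\varphi''$ of a fixed element of $(I'')^{Q''}$. Therefore
\begin{equation} \label{eq:c}
|c(\varphi_T)| \lesssim \|e''(z)\|.
\end{equation}
As $\varphi_T$ is bounded, \eqref{eq:c} holds for every $c \in I^Q$. It remains to bound $\|e''(z)\|$ by the value at $T$ of a single morphism lying in $I$.

\emph{Step 3: the estimate.} By Lemma~\ref{lem:dom}, there are finitely many generators $F_1,\dots,F_m$ of the form \eqref{eq:gens} such that
\begin{equation} \label{eq:e2}
\|e''(z)\| \lesssim \sum\nolimits_i \|e_{F_i}(z)\|.
\end{equation}
Let $f_1,\dots,f_m$ be the corresponding elements of $I$. Fix $i$, and write $f=f_i$ and $F=F_i=f(\theta(-,r_0))$, with $r_0 \in W(U)$.

We work over $V \oplus U$. Put $x=r_0-r \in W(V \oplus U)$, which is bounded. Then $\theta(z,r_0)=T+tx$. For $g \in \Hom(V,U)$, the map $V \oplus U \to U$ that is $g$ on $V$ and the identity on $U$ sends this tensor to $\theta(gz,r_0)$. So $e_F(z)$ is the restriction of the polynomial $e_f(T+tx)$ to maps of this form. Restriction is linear and natural in $V$, whence
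\[
\|e_F(z)\| \lesssim \|e_f(T+tx)\|.
\]
Expand $e_f(T+tx)=\sum_{j \ge 0} t^j\, \tau_j(T,x)$. The sum is finite, each $\tau_j$ is a morphism on $P \oplus W$, and $\tau_0(T,x)=e_f(T)$. Each coordinate of $\tau_j$ is a polynomial in $x$ whose coefficients are $j$-fold derivatives of elements of $I$ in the directions of $W$. So $\tau_j$ lies in the ideal of $A_{P \oplus W}$ generated by $I_j$.

For $j \ge 1$, Lemma~\ref{lem:dom} bounds $\|\tau_j(T,x)\|$ by the values at $T$ of finitely many morphisms lying in $I_j$. Since $e_{\min(j,s)}$ controls $I_j$, we get $\|\tau_j(T,x)\| \lesssim a_j$. With \eqref{eq:newton}, this yields
\[
\|e_F(z)\| \lesssim \|e_f(T)\|+a_0.
\]
Combining this with \eqref{eq:c} and \eqref{eq:e2}, we find that (c) holds for $e=(e_0,e_{f_1},\dots,e_{f_m})$. Neither $e$ nor $Q$ depends on $V$, $T$ or $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Put $I_j=\partial^j I$ and $I_\infty=\bigcup_j I_j$. The ideal $I_\infty(V)$ is stable under all derivatives in the directions of $W(V)$. Let $f \in I_\infty(V)$. In coordinates on $W(V)$, Taylor's formula reads
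\[
f(y,0)=\sum_\kappa \frac{(-w)^\kappa}{\kappa!}\, (\partial^\kappa f)(y,w),
\]
so $f(y,0) \in I_\infty(V)$. Applying this to the derivatives of $f$, we see that all coefficients of $f$, as a polynomial in $w$, lie in $I_\infty(V)$. Thus $I_\infty$ is generated by the ideal $I_\infty \cap A_{P^\circ}$ of $A_{P^\circ}$.

The functor $P^\circ$ is small. By induction and Lemma~\ref{lem:control}, some morphism $e_\infty$ controls $I_\infty \cap A_{P^\circ}$. By Lemma~\ref{lem:dom}, it also controls $I_\infty$. Its coordinates generate a finitely generated ideal, so it lies in $I_s$ for some $s \ge 1$. It therefore controls every $I_j$ with $j \ge s$.

Proposition~\ref{prop:step} now applies to $I_{s-1}$. So the theorem holds for $I_{s-1}$, and $I_{s-1}$ is controlled by Lemma~\ref{lem:control}. If $s>1$, the proposition then applies to $I_{s-2}$, and so on. After $s$ steps we reach $I_0=I$.
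\end{proof}

\section{Remarks and complements} \label{sec:rmk}

\subsection{Algebraic consequences}

Theorem~\ref{mainthm} gives a Nullstellensatz whose exponent is independent of the dimension.

\begin{proposition} \label{prop:null}
For every ideal $I$ of $A_P$ there is $k$ such that $\big(\sqrt{I(V)}\big)^k \subset \overline{I(V)}$ for all $V$.
\end{proposition}

\begin{proof}
Take $Q$ and $e$ from Theorem~\ref{mainthm}, and choose $k$ with $\big(\sqrt{I^Q}\big)^k \subset I^Q$. If $f \in \sqrt{I(V)}$, then $f(\varphi(q))$ is a polynomial in $q$ with coefficients in $\sqrt{I^Q}$. So if $f \in \big(\sqrt{I(V)}\big)^k$, the coefficients lie in $I^Q$. Now argue as in Corollary~\ref{cor:basis}.
\end{proof}

\begin{remark}
The integral closure cannot be omitted here. Let $P=\Sym^2$, and let $I$ be generated by the summand $\bS_{(4)}(V^*)$ of $\Sym^2(\Sym^2 V^*)$. The zero locus of $I$ is the origin. Every constituent of $I$ has first row of length at least $4$. So the $n \times n$ determinant, which has type $(2^n)$, does not lie in $I$ for any $n$.
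\end{remark}

Corollary~\ref{cor:basis} also gives actual generators at many points.

\begin{proposition}
Let $J \subset I$ be as in Corollary~\ref{cor:basis}. For every $V$, the ideals $J(V)$ and $I(V)$ agree near every point at which $I(V)$ is generated by a regular sequence.
\end{proposition}

\begin{proof}
Work in the local ring at such a point, with maximal ideal $\mathfrak{m}$. As $I$ is integral over $J$, we have $I^{k+1}=JI^k$ for some $k$ \cite[Corollary 1.2.5]{HS}. By hypothesis, $\bigoplus_i I^i/\mathfrak{m} I^i$ is the polynomial ring on $I/\mathfrak{m} I$. The linear forms coming from $J$ generate all its forms of degree $k+1$, so they span $I/\mathfrak{m} I$. Now apply Nakayama's lemma.
\end{proof}

\begin{remark}
There is a version of Corollary~\ref{cor:basis} for modules. A submodule $N$ of $A_P \otimes E^*$ consists of functions on $P \oplus E$ that are linear in the second variable. Apply the corollary to the ideal they generate. We get a finitely generated submodule $N_0 \subset N$ such that every element of $N$ is integral over the ideal generated by $N_0$.
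\end{remark}

\subsection{Forms in many variables}

The {\bf strength} of a form of degree $d \ge 2$ is the least number of reducible forms that add up to it. The forms of strength at most $r$ need not make up a closed set \cite{BBOV}, so the factors in a shortest decomposition may have to be very large. Limits of such forms still have bounded strength \cite{BDE}. We can bound the sizes of the factors as well as their number.

\begin{theorem}
Given $d \ge 2$ and $r$, there are $R$ and $C$ with the following property. Let $T \in \Sym^d V$ be a limit of forms of strength at most $r$, with $\|T\| \le 1$. Then $T=\sum_{i=1}^R u_iv_i$, where the $u_i$ and $v_i$ are forms of positive degree and norm at most $C$.
\end{theorem}

\begin{proof}
Let $X(V)$ be the closure of the set of forms of strength at most $r$. It is an algebraic set of dimension $O((\dim V)^{d-1})$, so $X(V) \ne \Sym^d V$ for large $V$. Apply Theorem~\ref{mainthm} to the ideal of $X$. For $T \in X(V)$, part (c) shows that $\varphi_T$ maps $Q$ into $X$.

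Write $\varphi_T$ as in \eqref{eq:polar}. It has no constant term, as $\Sym^d$ is pure. If its linear term were nonzero on a simple summand of $Q$, then $\varphi_T$ would map that summand onto $\Sym^d$. So it has no linear term either.

Embed $Q$ in a direct sum of tensor powers. Every natural linear map $V^{\otimes d} \to \Sym^d V$ is a multiple of symmetrization. Hence $T=\varphi_T(q_T)$ is a linear combination of a fixed number of products, each of at least two symmetrized components of $q_T$. The coefficients and the factors are bounded by (b).
\end{proof}

\begin{example}
Fix a degree $d$ and polynomials $F_1,\dots,F_m \in \bC[z_1,\dots,z_r]$ with a common zero. Let $p=(p_1,\dots,p_r)$ consist of polynomials of degree at most $d$, in any number of variables. Suppose that $\|p\| \le 1$ and $\|F_j(p)\| \le \delta$ for all $j$. By Corollary~\ref{cor:loj}, there is an exact solution of $F_1=\cdots=F_m=0$ in polynomials of degree at most $d$ within distance $C\delta^{1/k}$ of $p$. Here $C$ and $k$ do not depend on the number of variables.
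\end{example}

\subsection{Testing entanglement}

Fix $d$. A {\bf property} of $d$-partite states is a system of nonempty subsets $X(V_1,\dots,V_d) \subset H=V_1 \otimes \cdots \otimes V_d$, closed in the Euclidean topology and under complex scaling. We require that membership is unchanged by isometric embeddings $V_i \to V_i'$.

A {\bf $\delta$-test with $N$ copies} is an operator $0 \le R \le 1$ on $H^{\otimes N}$ satisfying two conditions for unit vectors $T$. The rejection probability $\langle T^{\otimes N}, R\, T^{\otimes N} \rangle$ must be $0$ if $T \in X$, and at least $2/3$ if $\dist(T,X) \ge \delta$. The best known example is the product test of Harrow and Montanaro \cite{HM}.

The following theorem is an analogue of the Alon--Shapira characterization of the graph properties that are testable with one-sided error \cite{AS}. Here the bound is always polynomial.

\begin{theorem}
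For a property $X$, the following are equivalent:
\begin{enumerate}[\rm (a)]
\item For all $V_1,\dots,V_d$ and all $\delta>0$ there is a $\delta$-test.
\item Every $X(V_1,\dots,V_d)$ is Zariski closed.
\item There are $C$ and $k$ such that, for all $V_1,\dots,V_d$ and all $0<\delta \le 1$, there is a $\delta$-test with at most $C\delta^{-k}$ copies.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (c) implies (a). If (a) holds, then $X$ is cut out by the polynomial equations $R\,T^{\otimes N}=0$, as $R$ ranges over all tests. This gives (b).

Assume (b). The unitary group is Zariski dense in the space of endomorphisms, so $X$ is stable under endomorphisms of the $V_i$. By embedding $V_i$ and $V_i'$ in $V_i \oplus V_i'$, we see that $X$ is stable under all linear maps $V_i \to V_i'$. In particular it is stable under orthogonal projections, so isometric embeddings preserve the distance to $X$. We may therefore assume that all the $V_i$ are equal to $V$.

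By Corollary~\ref{cor:basis}, $X(V) \subset V^{\otimes d}$ is the zero locus of a morphism $e(T)=\sum_{j=1}^D e_j(T^{\otimes j})$. Each term vanishes on $X(V)$, since $X(V)$ is a cone. Let $\Pi_j$ be the orthogonal projection of $H^{\otimes j}$ whose kernel is spanned by the $S^{\otimes j}$ with $S \in X(V)$. Then $e_j=e_j \Pi_j$, so by Lemma~\ref{lem:norm},
\[
\|e(T)\| \lesssim \max\nolimits_j \|\Pi_j T^{\otimes j}\|.
\]
Let $T$ be a unit vector at distance at least $\delta$ from $X(V)$. By Corollary~\ref{cor:loj}, we have $\|\Pi_j T^{\otimes j}\|^2 \ge c\,\delta^{2k}$ for some $j$, where $c>0$ and $k$ are independent of $V$. Measure each $\Pi_j$ on $\lceil 2c^{-1}\delta^{-2k} \rceil$ disjoint groups of $j$ copies, and reject if any of these measurements has outcome $1$. This never rejects an element of $X$, and it rejects $T$ with probability at least $1-\exp(-2)>2/3$.
\end{proof}

\begin{thebibliography}{BDES2}

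\bibitem[AS]{AS} Noga Alon, Asaf Shapira, A characterization of the (natural) graph properties testable with one-sided error, {\it SIAM J. Comput.} {\bf 37} (2008), 1703--1727.

\bibitem[BBOV]{BBOV} Edoardo Ballico, Arthur Bik, Alessandro Oneto, Emanuele Ventura, The set of forms with bounded strength is not closed, {\it C. R. Math. Acad. Sci. Paris} {\bf 360} (2022), 371--380.

\bibitem[BDE]{BDE} Arthur Bik, Jan Draisma, Rob H. Eggermont, Polynomials and tensors of bounded strength, {\it Commun. Contemp. Math.} {\bf 21} (2019), no.~7.

\bibitem[BDES1]{BDES1} Arthur Bik, Jan Draisma, Rob H. Eggermont, Andrew Snowden, The geometry of polynomial representations, {\it Int. Math. Res. Not. IMRN} (2023), no.~16.

\bibitem[BDES2]{BDES2} Arthur Bik, Jan Draisma, Rob H. Eggermont, Andrew Snowden, Uniformity for limits of tensors, preprint, 2023.

\bibitem[BCR]{BCR} Jacek Bochnak, Michel Coste, Marie-Fran\c{c}oise Roy, {\it Real Algebraic Geometry}, Springer-Verlag, Berlin, 1998.

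\bibitem[CDS]{CDS} Christopher Heng Chiu, Alessandro Danelon, Andrew Snowden, The singular locus of a GL-variety, arXiv:2605.30726.

\bibitem[D]{draisma} Jan Draisma, Topological Noetherianity of polynomial functors, {\it J. Amer. Math. Soc.} {\bf 32} (2019), no.~3, 691--707.

\bibitem[G]{ganapathy} Karthik Ganapathy, Non-noetherian GL-algebras in characteristic two, preprint, 2024.

\bibitem[HM]{HM} Aram W. Harrow, Ashley Montanaro, Testing product states, quantum Merlin--Arthur games and tensor optimization, {\it J. ACM} {\bf 60} (2013), no.~1.

\bibitem[HS]{HS} Craig Huneke, Irena Swanson, {\it Integral Closure of Ideals, Rings, and Modules}, London Mathematical Society Lecture Note Series {\bf 336}, Cambridge University Press, Cambridge, 2006.

\bibitem[K]{kane} Daniel M. Kane, A structure theorem for poorly anticoncentrated polynomials of Gaussians and applications to the study of polynomial threshold functions, {\it Ann. Probab.} {\bf 45} (2017), 1612--1679.

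\bibitem[L]{laz} Robert Lazarsfeld, {\it Positivity in Algebraic Geometry II}, Springer-Verlag, Berlin, 2004.

\bibitem[LT]{LT} Monique Lejeune-Jalabert, Bernard Teissier, Cl\^oture int\'egrale des id\'eaux et \'equisingularit\'e, {\it Ann. Fac. Sci. Toulouse Math.} (6) {\bf 17} (2008), 781--859.

\bibitem[NSS]{NSS} Rohit Nagpal, Steven V Sam, Andrew Snowden, Noetherianity of some degree two twisted commutative algebras, {\it Selecta Math. (N.S.)} {\bf 22} (2016), 913--937.

\bibitem[SS1]{expos} Steven V Sam, Andrew Snowden, Introduction to twisted commutative algebras, arXiv:1209.5122.

\bibitem[SS2]{SS} Steven V Sam, Andrew Snowden, Proof of Stembridge's conjecture on stability of Kronecker coefficients, {\it J. Algebraic Combin.} {\bf 43} (2016), 1--10.

\bibitem[Sn]{snowden} Andrew Snowden, Syzygies of Segre embeddings and $\Delta$-modules, {\it Duke Math. J.} {\bf 162} (2013), 225--277.

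\end{thebibliography}
\end{document}
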